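\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bA}{\mathbf A}
\newcommand{\ba}{\mathbf a}
\newcommand{\bC}{\mathbf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title{Equivariant instanton homology for all three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the four flavors of Miller Eismeier's equivariant instanton homology to every closed connected oriented 3-manifold with a $U(2)$-bundle. The resulting groups are functorial for every connected cobordism, over every principal ideal domain. This solves two problems of Daemi and Miller Eismeier. The proof uses perturbations which break the $SO(3)$ symmetry of the framed instanton equation, and recovers the symmetry up to coherent homotopy.
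\end{abstract}

\maketitle

\section{Introduction}

Floer's instanton homology \cite{Fl} is a Morse homology for the Chern--Simons functional on the space of irreducible connections over a 3-manifold $Y$. It is an invariant when $Y$ is an integer homology sphere, and also when the bundle is \emph{admissible}, so that no flat connection is reducible. In other cases the reducibles must be included. Kronheimer and Mrowka \cite{KM2} avoid them by a connected sum with $T^3$. Austin and Braam \cite{AB} proposed instead to do $SO(3)$-equivariant Morse theory on the space of framed connections.

Miller Eismeier \cite{ME} carried out the second program over an arbitrary PID $R$. His main theorem gives a functor $\widetilde I$ from a category $\mathsf{Cob}^{U(2),w}_{3,b}$ to modules over $H_*(SO(3);R)$, and he derives from it three further functors $I^+,I^-,I^\infty$. The objects of this category are \emph{weakly admissible}: either $b_1(Y)=0$ or the bundle is admissible. They also carry an auxiliary signature datum. The morphisms are subject to conditions which exclude obstructed reducible instantons, and they include a choice of chamber when $b^+=1$.

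Daemi and Miller Eismeier \cite{DME} removed the signature datum. Between rational homology spheres, they proved functoriality for negative-definite cobordisms over any PID, and for all cobordisms over fields of characteristic other than $2$. The first two problems in their introduction ask for functoriality under all cobordisms over any PID, and for an extension to $b_1(Y)>0$. Recently Daemi, Liu and Miller Eismeier \cite{DLM} constructed maps for cobordisms with $b^+>0$ between rational homology spheres, in their study of the mod $2$ theory. When $b_1(Y)\geq3$, obstructed reducibles can occur on the cylinder itself, so that even the differential was undefined in general \cite[Remark 1.9]{ME}.

We remove all of these restrictions. Let $\mathsf{Cob}^{U(2)}_{3,b}$ be the category whose objects are closed connected oriented 3-manifolds with a basepoint and a $U(2)$-bundle. A morphism is an isomorphism class of connected oriented cobordisms, equipped with a homology orientation, a homotopy class of paths between the basepoints, and a $U(2)$-bundle identified with the given ones on the boundary. Our main result is the following.

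\begin{theorem}\label{main}
For every PID $R$ there is a functor
$$\widetilde I:\mathsf{Cob}^{U(2)}_{3,b}\to \mathsf{Mod}^{r,\Z/8}_{H_*(SO(3);R)}$$
to relatively $\Z/8$-graded modules, with values finitely generated over $R$. Its composite with the forgetful functor $\mathsf{Cob}^{U(2),w}_{3,b}\to\mathsf{Cob}^{U(2)}_{3,b}$ is naturally isomorphic to the functor of \cite[Theorem 1.1]{ME}. For the product bundle on any $Y$ the grading is absolute.
\end{theorem}

The construction takes place at chain level, and so gives the other flavors too.

\begin{theorem}\label{flavors}
For every PID $R$ there are functors $I^+,I^-,I^\infty$ from $\mathsf{Cob}^{U(2)}_{3,b}$ to relatively $\Z/8$-graded $H^{-*}(BSO(3);R)$-modules, which extend those of \cite[Theorem 1.4]{ME} in the same sense. They form a natural exact sequence
$$\cdots\to I^+\xrightarrow{[3]}I^-\to I^\infty\xrightarrow{[-4]}I^+\to\cdots.$$
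The map $I^-\to I^\infty$ is $H^{-*}(BSO(3);R)$-linear, and so are the other two if $2$ is zero or invertible in $R$.
\end{theorem}

Since the forgetful functor discards the chamber, we obtain a statement about the original theory.

\begin{corollary}
Over any PID, the maps which \cite{ME} assigns to a weakly admissible cobordism with $b^+=1$ are independent of the chamber.
\end{corollary}

Here is the idea. A frame at the basepoint trivializes the adjoint bundle almost everywhere, by radial parallel transport. We use this trivialization to add an inhomogeneous term to the instanton equation. This achieves transversality at reducibles as easily as anywhere else, but it has two costs. First, the equation is no longer invariant. We compensate by letting the frame be rotated at finitely many marked points, which produces an $A_\infty$ action of the chains on $SO(3)$. Second, the equation does not survive Uhlenbeck limits, because a bubble can make the frame jump. But a jump has only four parameters, a time and a rotation, while a bubble lowers the index by eight. We therefore arrange the algebra to use only spaces of dimension zero and one, where no jump can occur.

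Several ingredients are borrowed. Non-invariant perturbations were used to define equivariant Floer homology in symplectic geometry by Seidel--Smith \cite{SS}, Hendricks--Lipshitz--Sarkar \cite{HLS} and Cazassus \cite{Caz}, among others. Our marked points come from Segal's model of $EG$ by step functions \cite{Se}. Perturbations which depend on the value of the functional, and are supported between its critical values, were introduced for monopoles by Fr\o yshov \cite{Fr1,Fr2}. Our use of a homotopy of the diagonal follows Zhou \cite{Zh}; compare \cite[\S7.2]{ME}. What is new is the perturbation of the framed instanton equation, the control of its Uhlenbeck limits, and the resulting construction.

\begin{remark}
We do not compare our maps for obstructed cobordisms with those of \cite{DME,DLM}, nor our groups with those defined for special manifolds with $b_1>0$ in \cite{AB}. Example \ref{ex:S2S2} computes the map of an obstructed cobordism. It is nonzero over $\Z$ and vanishes when $2$ is inverted.
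\end{remark}

\subsection*{Convention}
We write $G=SO(3)$, $\fg$ for its Lie algebra, and $C_*G$ for the dg-algebra $C_*^{\mathrm{gm}}(G;R)$ of \cite[\S6.1]{ME}. Connections have fixed determinant and gauge transformations have determinant one. Signs follow the Koszul rule.

\subsection*{Organization}
Section \ref{sec:pert} introduces the perturbations. Section \ref{sec:moduli} proves compactness, transversality and gluing for the perturbed equation; the results we import about the usual equation are stated there as (U), (E), (N) and (O). Section \ref{sec:floer} constructs the functors, and Section \ref{sec:compare} compares them with those of \cite{ME} and gives examples. The appendix collects the algebra.

\part{Moduli spaces without symmetry}

\section{Critical orbits and perturbations}\label{sec:pert}

\subsection{Nondegenerate orbits}
Fix an object $(Y,E,b)$ and a metric on $Y$. A framed connection is a pair $(A,p)$, where $p:\fg\to(\fg_E)_b$ is an oriented isometry. The group $G$ acts on frames on the right. We divide only by gauge transformations of degree zero, so that the Chern--Simons functional $\mathrm{cs}$ is real-valued, and we normalize its period to be $1$.

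Let $f$ be a holonomy perturbation as in \cite[\S3.1]{ME}, and put $\cL=\mathrm{cs}+f$. We take the weights defining the space of such $f$ large enough that $f$ and $\nabla f$ are smooth functions of a $C^0$ connection. The gradient $\nabla f$ is uniformly bounded in $C^0$, and its derivative is bounded on each $L^q(Y)$. A critical orbit is \emph{nondegenerate} if the Hessian normal to it is invertible. The next lemma is \cite[Theorem 3.8]{ME} without the hypothesis on $(Y,E)$, an extension anticipated in the remarks there.

\begin{lemma}
There is an $f$ for which every critical orbit of $\cL$ is nondegenerate.
\end{lemma}
\begin{proof}
We use three facts from \cite[Lemmas 3.2, 3.3 and 3.9]{ME}. Based holonomies separate points and tangent vectors of the framed configuration space. Modulo all gauge transformations, the critical set is proper over the space of perturbations. Finally, a self-adjoint Fredholm operator becomes invertible on adding a small multiple of a bounded symmetric operator which is definite on its kernel. By properness, each step below preserves what the earlier steps achieved, provided it is small.

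The finitely many central connections are critical for every $f$. The cylinder function built from $\sum_i|\operatorname{Ad}U_i-1|^2$, where the $U_i$ are holonomies along generators of $H_1(Y)$, has definite Hessian on $H^1(Y)\otimes\fg$ at each of them. A small multiple makes them nondegenerate, and hence isolated.

On the rest of the $SO(2)$-fixed locus, cylinder functions separate tangent vectors. By the Sard--Smale theorem we may make the critical points nondegenerate within this locus, and then they are finite in number. The cylinder function built from $\sum_{i,j}|U_iU_j-U_jU_i|^2$ vanishes with its gradient on all reducibles. At a non-central commuting tuple, the linearized commutators vanish only on the sum of the diagonal directions and the conjugation directions. So for sufficiently many loops, its Hessian is definite on each of the remaining finite-dimensional kernels. Add a small multiple. Sard--Smale then applies to the irreducibles.
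\end{proof}

Fix such an $f$. Each critical orbit $\alpha$ is a copy of $\pt$, $S^2$ or $G$. It has a \emph{level} $c(\alpha)=\cL(\alpha)$ and an index $i(\alpha)\in\Z$, defined up to an overall constant. The relative grading $\gr(\alpha,\beta)=i(\alpha)-i(\beta)$ is the expected dimension of the space of parameterized framed instantons from a given point of $\alpha$ to $\beta$ \cite[\S4.2]{ME}. Gauge transformations of nonzero degree shift $(c,i)$ by multiples of $(1,8)$, and there are finitely many orbits up to shifts. In particular $i-8c$ is bounded.

\subsection{Radial perturbations}
Between each two consecutive critical values choose an open interval, called a \emph{window}, whose closure contains no critical value. Make this choice invariant under integer translation. There is an $\epsilon>0$ such that
\begin{equation}\label{PS}
\|\nabla\cL(A)\|_{L^2}\geq\epsilon\quad\text{whenever $\cL(A)$ lies in a window.}
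\end{equation}
Indeed, a sequence with $\nabla\cL\to0$ has curvature bounded in $L^2$. By Uhlenbeck's theorem in dimension three, a subsequence converges modulo gauge, weakly in $L^2_1$, to a critical point, and the values of $\cL$ converge modulo $\Z$.

To each window $w$ assign an open interval $J_w\subset(0,1)$. We require that the closures of these intervals be disjoint, and that higher windows receive earlier intervals. We call $[0,1]$ the \emph{timeline}. A \emph{radial perturbation} is a smooth function $h(c,s)$ with values in $\Omega^1(Y;\fg)$ which vanishes outside $\bigcup_w w\times J_w$ and satisfies
\begin{equation}\label{small}
\sup_c\int\|h(c,s)\|_{L^2(Y)}\,ds<\epsilon/2 .
\end{equation}
We do not ask that $h$ be periodic in $c$.

Here and below, functions which are to vanish outside an open set $\Omega$ are drawn from the following separable Banach space. Choose a countable dense subset of $C^\infty_c(\Omega)$, and take weighted $\ell^1$ sums of its elements, with weights so large that every derivative converges uniformly. Such a sum vanishes to infinite order off $\Omega$, and it tends to zero at infinity together with all its derivatives. \emph{Generic} means belonging to a residual subset.

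For a framed connection $(A,p)$ and $v\in\Omega^1(Y;\fg)$, define $\Theta_{A,p}v$ at a point $y$ by applying $p$ to $v(y)$ and then transporting along the minimizing geodesic from $b$ to $y$. This makes sense off the cut locus, which has measure zero. Thus $\Theta_{A,p}v$ is an $L^\infty$ form with values in $\fg_E$. The operator $\Theta_{A,p}$ is a pointwise isometry, it is gauge equivariant, and it satisfies
\begin{equation}\label{theta}
\Theta_{A,pg}v=\Theta_{A,p}(gv).
\end{equation}

\section{Moduli spaces of marked instantons}\label{sec:moduli}

\subsection{Cylinders}
Let $\ba=[a_1|\cdots|a_m]$ be a sequence of smooth cubes $a_j:[0,1]^{d_j}\to G$, possibly empty. Put
$$\Delta(\ba)=\{0\leq s_1\leq\dots\leq s_m\leq1\}\times\prod_j[0,1]^{d_j},\qquad|\ba|=\dim\Delta(\ba).$$
We orient it by the order $(s_1,u_1,\dots,s_m,u_m)$, where $u_j$ is the coordinate on the $j$th cube. The $s_j$ are called \emph{marks}. A point of $\Delta(\ba)$ determines the step function and total rotation
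$$g(s)=\prod_{s_j<s}a_j(u_j),\qquad g_+=a_1(u_1)\cdots a_m(u_m).$$

Let $\bA$ be a connection on $\R\times Y$, and let $p(t)$ be an $\bA$-parallel frame along $\R\times\{b\}$. Write $\dot\bA=\iota_{\partial_t}F_\bA$, and call $c(t)=\cL(\bA(t))$ the \emph{clock}. Our equation is
\begin{equation}\label{eq}
\dot\bA(t)=-\nabla\cL(\bA(t))+\Theta_{\bA(t),p(t)}\int g(s)\,h(c(t),s)\,ds .
\end{equation}
When the clock is outside the windows, and in particular near critical orbits, this is the usual perturbed ASD equation. By \eqref{PS} and \eqref{small}, solutions satisfy
\begin{equation}\label{lyap}
c'(t)\leq-\tfrac12\|\nabla\cL(\bA(t))\|^2_{L^2}.
\end{equation}
So a nonconstant solution from $\alpha$ to $\beta$ has $c(\alpha)>c(\beta)$, and its clock takes each value in each intermediate window exactly once.

For $c(\alpha)>c(\beta)$, let $M(\alpha,\beta)(\ba)$ be the space of pairs consisting of a point of $\Delta(\ba)$ and a gauge class of solutions $(\bA,p)$ from $\alpha$ to $\beta$. We remove translations by requiring $c(0)$ to be the midpoint of the first window below $c(\alpha)$. The endpoint maps are
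$$e_-=[\bA(-\infty),p(-\infty)]\in\alpha,\qquad e_+=[\bA(\infty),p(\infty)g_+]\in\beta .$$

Two observations will be used repeatedly. First, the faces of $\Delta(\ba)$ give spaces of the same kind. On $s_j=s_{j+1}$ the cubes $a_j$ and $a_{j+1}$ are multiplied. On $s_m=1$ the last cube affects only $e_+$. On $s_1=0$, by \eqref{theta}, we may absorb the first cube into the frame, so that it affects only $e_-$. Second, call a mark \emph{idle} if it lies away from the intervals $J_w$ of the windows which the clock crosses. Moving an idle mark changes neither the equation nor the endpoints.

\subsection{Cobordisms and families}\label{sec:cob}
Let $W:Y\to Y'$ be a cobordism with path $\gamma$, and attach cylindrical ends. We divide the result into \emph{tubes} and a compact \emph{core}. The tubes are the two ends and, when $W$ is a composite, possibly a neck $(-\ell,\ell)\times Y_1$. On the tubes, and on collars adjoining them, the metric, the bundle, the path and the holonomy perturbation are of product form. On the core we allow any metric and any holonomy perturbation made from the interior perturbations of \cite[\S4.1]{ME} and terms $\chi(t)\nabla f$ on product regions. Frames are parallel along $\gamma$. We add two kinds of term to the equation.

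A \emph{tube term} has the form of the last term in \eqref{eq}, with $h$ replaced by a function $k(t,c,s)$ which vanishes unless $t$ is in the tube and $c$ is in a window.

A \emph{core term} has a \emph{source}, which is a unit time interval $J$ in a tube, and a \emph{target}, which is a compact region $X$ in the core. Let $\R\times B$ be a tubular neighborhood of $\gamma$ which is of product form on the tubes, with $B$ a small ball. For $(t,y,x)\in J\times B\times X$, let $\lambda_{t,y,x}$ be the following path. It runs radially from $\gamma(t)$ to $(t,y)$, then along $\R\times\{y\}$ to a fixed cross-section in the component of the core containing $x$, and then to $x$ along a minimizing geodesic of a fixed auxiliary metric on that component. The core term is the self-dual form
\begin{equation}\label{core}
x\mapsto\iiint \operatorname{Hol}_\bA(\lambda_{t,y,x})\,p(t)\,g(s)\,k(t,s,y,x)^+\,dt\,ds\,dy ,
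\end{equation}
where $k$ has values in $\Lambda^2T^*_xW\otimes\fg$ and vanishes unless $t$ is interior to $J$ and $x$ to $X$. We use three properties of the paths, and allow any measurable family which has them. Their lengths are bounded. Almost all of them miss any given point. After the first radial segment, they meet the tubes only along lines $\R\times\{y\}$.

Suppose radial perturbations $h$ and $h'$ are given on the ends, and that there is no neck. \emph{Data} on $W$ use the timeline $[0,3]$, so that the marks range over this interval. They consist of a metric and holonomy perturbation, the terms $h(c,s)$ and $h'(c,s-2)$ on the two ends (cut off near the core), and finitely many tube and core terms supported in $1<s<2$. We require the total on each tube to satisfy \eqref{small}, uniformly in $t$, so that \eqref{lyap} holds there. This defines spaces $M^W(\alpha,\beta)(\ba)$. Their gradings are $\gr^W(\alpha,\beta)=i(\alpha)-i(\beta)+n_W$ for a constant $n_W$.

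We also use two kinds of one-parameter family. The first is a path of data over $[0,1]$, with $h$ and $h'$ fixed. The second is the \emph{stretching family} of data on $W_1:Y\to Y_1$ and $W_2:Y_1\to Y'$. Here we join the two cobordisms by a neck with $\ell\in[\ell_0,\infty)$, and cut off their tube terms at the middle of the neck. The timeline is $[0,5]$, with $W_1$ using $[0,3]$ and $W_2$ using $[2,5]$. Both then place the radial perturbation of $Y_1$ in $[2,3]$, and it runs along the neck.

A \emph{correction} to data, or to a family, consists of a small tube term on each tube and small core terms whose targets cover the core, all supported in $1<s<2$. In a family it depends on the parameter, vanishes at the boundary values, and decays as $\ell\to\infty$. For a stretching family we use one core term for each $W_j$, with source just before its target, so that no path crosses the neck.

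Because the new terms are only $L^\infty$, we use connections of class $L^{10}_{1,\delta}$, with a small exponential weight $\delta$ on the ends. Gauge transformations have one more derivative and are asymptotic to the stabilizers of the limits.

\begin{lemma}\label{smooth}
The new terms are uniformly bounded in $L^\infty$. As maps to $L^{10}_\delta$, they depend smoothly on $(\bA,p)$, on the point of $\Delta(\ba)$ and on the perturbation, and their derivatives in $\bA$ are compact.
\end{lemma}
\begin{proof}
The bound is clear. Near a given configuration, the clock avoids the closed windows outside a fixed compact set, so the terms are supported in, and depend only on, a compact part of the manifold. There the inclusion $L^{10}_1\subset C^{0,\nu}$ is compact for $\frac12<\nu<\frac35$. The functional $\cL$ is smooth on $C^{0,\nu}(Y)\subset L^2_{1/2}(Y)$. Holonomy is given by a power series in a $C^0$ connection which converges uniformly over paths of bounded length. So the terms are smooth maps $C^{0,\nu}\to L^\infty$. Smoothness in the marks follows from
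$\int gh\,ds=\sum_j a_1\cdots a_j\int_{s_j}^{s_{j+1}}h\,ds$, where $s_0$ and $s_{m+1}$ are the ends of the timeline.
\end{proof}

The equation is therefore Fredholm, with the same index and determinant line as the usual one.

A \emph{correspondence} $Z:N\to N'$ between closed oriented manifolds is a manifold with corners with smooth maps $e_-$ to $N$ and $e_+$ to $N'$. Its \emph{degree} is $|Z|=\dim Z-\dim N$, and we write $ZZ'$ for the fiber product $Z\times_{N'}Z'$. The expected degrees of $M(\alpha,\beta)(\ba)$ and $M^W(\alpha,\beta)(\ba)$ are $\gr(\alpha,\beta)-1+|\ba|$ and $\gr^W(\alpha,\beta)+|\ba|$, with one added for a family.

\subsection{Uhlenbeck limits}

\begin{definition}
An \emph{ideal solution} from $\alpha$ to $\beta$ of charge $\kappa\geq1$ lives on a bundle whose instanton number has been lowered by $\kappa$, and has at most $\kappa$ \emph{jumps}. Each jump occurs either at a variable time in a tube, or at a fixed point of $\gamma$ in a component of the core. The frame is parallel between jumps, and is multiplied by an arbitrary element of $G$ at each of them. The clock is $\cL(\bA(t))$ minus an integer-valued function which is nondecreasing on each tube and changes only at jumps; its limits are $c(\alpha)$ and $c(\beta)$. With this frame and clock, $\bA$ satisfies the same equation as before.
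\end{definition}

There are countably many discrete types of ideal solution. For each type the equation is a smooth Fredholm problem in which the jumps are parameters. To see smoothness in the jump times, fix them locally by a family of reparameterizations of the time coordinate in the tubes. This changes the coefficients of the equation smoothly, and it preserves the paths used in \eqref{eq} and \eqref{core}.

On the cylinder we do not divide ideal solutions by translation. Inequality \eqref{lyap} still holds for $\cL(\bA(t))$, and the windows are periodic. So either $\bA$ is constant, or its clock spends an interval of time in a window. In the constant case we replace the moduli space by $\alpha\times\beta\times\Delta(\ba)$, with the projections as endpoint maps. We call all of these spaces \emph{ideal moduli spaces}.

\begin{lemma}\label{codim}
The expected dimension of an ideal moduli space is at least $3$ less than that of the ordinary moduli space with the same limits and cubes.
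\end{lemma}
\begin{proof}
The index falls by $8\kappa$. The jumps add at most $4\kappa$ parameters and translation adds at most one. In the constant case we are comparing the degree $\dim\beta+|\ba|\leq3+|\ba|$ with $8\kappa-1+|\ba|$.
\end{proof}

We use two standard results.

\smallskip
\noindent\textbf{(U)} \cite[\S3]{Kr}, \cite[\S4.3]{ME}. \emph{Suppose a sequence of connections has $F$ bounded in $L^2$ and $F^+$ bounded in $L^\infty$. Then a subsequence converges modulo gauge, weakly in $L^{10}_{1,\mathrm{loc}}$, off a finite set of bubble points. The limit extends to an $L^{10}_{1,\mathrm{loc}}$ connection on a bundle whose instanton number is lowered by a positive integer at each bubble point.}

\smallskip
\noindent\textbf{(E)} \cite[\S\S4.2, 5.5]{Don}. \emph{A solution of the usual perturbed equation which stays sufficiently near a nondegenerate critical orbit, on a finite or half-infinite cylinder, approaches that orbit exponentially in the distance from the boundary. The estimate holds for all derivatives, uniformly in the length.}

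\begin{proposition}\label{compact}
\begin{enumerate}
\item For given data or a given family on $W$, there is a constant $C$ such that $M^W(\alpha,\beta)(\ba)$ is empty if $c(\beta)>c(\alpha)+C$.
\item Every sequence in a marked moduli space has a subsequence which converges to a point of a product $Z_1\cdots Z_n$ of ordinary or ideal moduli spaces, among which the marks are distributed in order. The endpoint maps converge. If $n=1$ and $Z_1$ is ordinary, this is convergence in the original space.
\end{enumerate}
\end{proposition}
\begin{proof}
The self-dual curvature is bounded in $L^\infty$. By the Chern--Weil formula, the drop in the clock across a component of the core is therefore a positive multiple of $\int|F|^2$, up to a bounded error. With \eqref{lyap} this proves (1). It also bounds $\int|F|^2$ on the core and $\int\|\nabla\cL\|^2dt$ on the tubes. On the tubes $|F|\leq C(|\nabla\cL|+1)$ pointwise, so (U) applies on compact sets and on their translates.

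Consider one such local limit. We may assume that the points of $\Delta(\ba)$ converge. At a time whose slice contains no bubble point, the slices converge in $C^{0,\nu}$. Hence the radial transports converge, and the clocks, being bounded, converge to a clock of the kind allowed above. Between consecutive bubble times the frames are parallel for connections which converge locally uniformly. Since $G$ is compact, a subsequence of the frames converges there to a parallel frame. The same holds along $\gamma$ in the core, where all the jumps can be combined into one. Almost every path $\lambda_{t,y,x}$ misses the bubble points. So the new terms converge boundedly and almost everywhere, and hence in $L^{10}_{\mathrm{loc}}$. The holonomy perturbations do too \cite[\S4.1]{ME}. The limit is therefore an ordinary or ideal solution, and by elliptic estimates the convergence is strong off the bubble points. If the limit is taken along translates which leave the core behind, the tube terms tend to zero and the limit solves \eqref{eq}.

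Given $\eta>0$, only a bounded number of unit intervals have $\int\|\nabla\cL\|^2dt>\eta$. For small $\eta$, the local result shows that on each remaining long stretch the solution stays near one critical orbit. There the clock avoids the windows, so (E) applies. This gives convergence to a broken trajectory, with weighted convergence on the ends. It also gives convergence of the parallel transport along each stretch, so the limiting frames match.

It remains to distribute the marks. Suppose the trajectory breaks at $\rho$. Cut the timeline at a point $s_\rho$ in the gap between the intervals $J_w$ of the two windows adjacent to $c(\rho)$. The clock is monotone on tubes, so the pieces before the break see only $g|_{s<s_\rho}$, and those after it see only $g|_{s>s_\rho}$. Give each side its own marks, and absorb $g(s_\rho)$ into the frame of the later pieces using \eqref{theta}.
\end{proof}

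\subsection{Transversality}
A cube $a$ in $G$ defines a correspondence $(x,u)\mapsto(x,xa(u))$ from each orbit to itself. Fix a countable set of cubes which contains the identity and is closed under faces and products. From now on $\ba$ is drawn from this set. For each critical orbit $\alpha$, fix a countable set of compact correspondences $\pt\to\alpha$, $\alpha\to\alpha$ and $\alpha\to\pt$, called \emph{connectors}. It should contain the identity and be closed under faces and multiplication by the cubes. Both sets will be specified in Section \ref{sec:diag}.

\begin{definition}
A \emph{string} is a fiber product $T_0Z_1T_1\cdots Z_nT_n$, where the $Z_j$ are ordinary or ideal marked moduli spaces and the $T_j$ are connectors. It is \emph{closed} if it goes from $\pt$ to $\pt$. It is \emph{regular} if its defining equations, including the matching conditions, have surjective linearization on every stratum. A radial perturbation is regular if all its strings are. Data or families on $W$, with regular ends, are regular if all strings with one factor on $W$ are.
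\end{definition}

\begin{proposition}\label{trans}
\begin{enumerate}
\item A generic radial perturbation is regular.
\item Fix data or a family on $W$, and countably many smooth maps from manifolds to the products $\alpha\times\beta$. After a generic correction, every ordinary or ideal marked moduli space of $W$ is cut out transversely over the interior of the parameter space, and $(e_-,e_+)$ is transverse to the given maps, on every stratum. The correction may be omitted on a neck which carries no new terms.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a solution, nonconstant if it is on the cylinder. Hold fixed its point of $\Delta(\ba)$, its jumps and any family parameter. We claim that the joint linearization of the equation, the two endpoint maps, and the normalization of $c(0)$ when present, is surjective as $(\bA,p)$ and the perturbation vary. The image is closed and of finite codimension, by Lemma \ref{smooth}. So let $(\psi,\eta_-,\eta_+,\mu)$ annihilate it, where $\psi$ is a self-dual form in the dual of $L^{10}_\delta$, the $\eta_\pm$ are covectors on the orbits, and $\mu\in\R$. The \emph{active set} is the union of the core and of the slices at which the clock is in a window. It has nonempty interior. On a neck where the correction is omitted, no slice is counted as active.

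\emph{Step 1: $\psi$ vanishes on the active set.} On the cylinder, vary $h$ by $\phi(c)\zeta(s)v$. Here $\phi$ is supported in a window $w$, and $\zeta$ has integral one and is supported in a subinterval of $J_w$ on which $g$ has a constant value $g_0$. Regarding $\psi$ as a path of 1-forms, we get
$$\int\phi(c(t))\,\big\langle\psi(t),\Theta_{\bA(t),p(t)}g_0v\big\rangle\,dt=0 .$$
The clock is injective on $c^{-1}(w)$ and $\phi$ is arbitrary, so the inner product vanishes for almost every $t\in c^{-1}(w)$. Since $v$ is arbitrary and $\Theta$ is a pointwise isometry, $\psi(t)=0$ for almost all such $t$. On a cobordism, tube terms give the same conclusion directly, as they may depend on $t$. Varying $k$ in \eqref{core} shows that $\psi(x)=0$ for almost every $x$ in the core.

The derivatives of all the new terms, and of any interior holonomy perturbation, take values supported in the active set. They therefore pair to zero with $\psi$.

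\emph{Step 2: $\eta_+=0$ and $\mu=0$.} Fix $p(-\infty)$, and vary $\bA$ by a form supported in the interior of the active set. The variation of the equation pairs to zero with $\psi$. The component of the form along $\gamma$ rotates $p(\infty)$ in any direction we like. On the cylinder this can be done with a multiple of $dt$, which does not change the clock. So $\eta_+=0$. If the normalization is present, time $0$ is active and $\nabla\cL(\bA(0))\neq0$, so a spatial variation gives $\mu=0$.

\emph{Step 3: $\psi=0$ and $\eta_-=0$.} We now know that $\psi$ annihilates the usual linearized ASD operator on compactly supported forms. Consider a tube together with its collars, and let $L_0$ be the self-adjoint operator on $\Omega^0\oplus\Omega^1$ given by the extended Hessian at a fixed smooth connection. The path $z=(0,\psi)$ satisfies $z'-L_0z=V(t)z$, where $V(t)$ is bounded on each $L^q(Y)$, locally uniformly in $t$. Elliptic bootstrapping gives $z\in L^2_{1,\mathrm{loc}}$. For compactly supported $u$ and $\tau>0$, expanding the square and integrating the cross term by parts gives
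$\|u'-(L_0+\tau t)u\|^2\geq\tau\|u\|^2$. Equivalently,
$$\|e^{\tau t^2/2}(\partial_t-L_0)u\|^2\geq\tau\|e^{\tau t^2/2}u\|^2 .$$
By Step 1, $z$ vanishes near some time $t_1$. Place the origin at any other time, and take $u$ to be the part of $z$ between $0$ and $t_1$, cut off near $0$. For large $\tau$ the term $Vu$ is absorbed, and letting $\tau\to\infty$ shows that $z$ vanishes between the cutoff and $t_1$. Thus $\psi=0$. Varying $p(-\infty)$ now gives $\eta_-=0$, and the claim follows.

Part (2) is now the Sard--Smale theorem, applied to countably many problems. For (1), note that different factors of a string cross disjoint sets of windows, so Step 1 applies to all of them simultaneously. The universal product of the factors is therefore a manifold which submerses onto the product of all their endpoint orbits; for constant ideal factors this is true by definition. Apply Sard--Smale again.
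\end{proof}

Taking the given maps in (2) to be products of strings on the two ends, we see that regular data exist. We also see that a family which is regular over its boundary can be corrected to a regular family. For $W_1$ and $W_2$, choosing the data on $W_2$ second makes the strings with a factor on each of them regular. We include this condition in the regularity of a stretching family.

\subsection{Gluing and orientations}
We orient a correspondence relative to $e_-$, and orient its boundary by placing the outward normal first in this relative orientation. Then $\partial(ZZ')=(\partial Z)Z'+(-1)^{|Z|}Z\,\partial Z'$. We need two more results from \cite{ME}.

\smallskip
\noindent\textbf{(N)} \cite[\S4.7]{ME}. \emph{Let $\rho$ be a nondegenerate critical orbit. For $T_0\leq T\leq\infty$, a neighborhood of the constants in the space of framed $L^2_3$ solutions of the usual equation on $[-T,T]\times Y$ is parameterized by a fixed Hilbert disc bundle $\mathcal K$ over $\rho$. For $T=\infty$, a solution is a pair of solutions on half-cylinders with the same framed limit. The restriction maps from $\mathcal K$ to framed boundary values are smooth in finite $T$, and converge in $C^\infty_{\mathrm{loc}}$ as $T\to\infty$. The neighborhoods contain all solutions within a fixed distance of the constants in the weighted norm.}

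\smallskip
\noindent\textbf{(O)} \cite[Chapter 5]{ME}. \emph{A choice in a two-element set for each critical orbit, together with a homology orientation of $W$, orients the determinant lines compatibly with linear gluing. The resulting signs for once-broken ends are}
\begin{equation}\label{signs}
\begin{split}
\partial_\infty M(\alpha,\beta)&=\sum_\rho(-1)^{\gr(\alpha,\rho)}M(\alpha,\rho)M(\rho,\beta),\\
\partial_\infty M^W(\alpha,\beta)&=\sum_\rho M(\alpha,\rho)M^W(\rho,\beta)-\sum_{\rho'}(-1)^{\gr^W(\alpha,\rho')}M^W(\alpha,\rho')M(\rho',\beta).
\end{split}
\end{equation}
\emph{For a long neck, the moduli space of a composite is oriented as $M^{W_1}M^{W_2}$.}

\smallskip
These are stated in \cite{ME} under its standing hypotheses. The proof of (N) is local near $\rho$ and uses only its nondegeneracy. The proof of (O) is linear and uses only the nondegeneracy of the limits. Both therefore apply here. We orient marked moduli spaces with $\Delta(\ba)$ last and any family parameter first.

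\begin{proposition}\label{ends}
For regular data, consider a closed string without ideal factors. If its dimension is $0$, it is finite. If its dimension is $1$, it has finitely many boundary points, which lie on the faces of the parameter spaces and connectors, and finitely many ends. The ends correspond to the points of the $0$-dimensional strings obtained by breaking one factor in two and splitting its marks as $\ba=[\ba'|\ba'']$. Their signs are given by \eqref{signs}, with parameters reordered by the Koszul rule. A stretching family has the further ends $M^{W_1}(\ba')M^{W_2}(\ba'')$ at $\ell=\infty$.
\end{proposition}
\begin{proof}
By Proposition \ref{compact}, any sequence has a limit in some string, and that string is regular. Each break lowers the expected dimension by one, and each ideal factor lowers it by at least three more. So there are no ideal factors, and there is at most one break, which can occur only in dimension one. The limit is then an isolated interior point $z$ of a $0$-dimensional string. Such a point has no idle marks, since they could be moved. It therefore makes no difference whether the two pieces share one timeline, cut at $s_\rho$, or each have their own.

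We show that exactly one end converges to $z$. Truncate the two pieces of $z$ which meet at $\rho$. Do this so far out that the discarded half-cylinders lie in the neighborhood of (N), and that the clock avoids the closed windows on them and on collars of the cuts. After shrinking $\mathcal K$, the solutions in (N) also solve our equation. On the truncated pieces use connections which are $L^{10}_1$, and are $L^2_3$ near the cuts. Precisely, take the norm
$$\|a\|_{L^{10}_{1,\delta}}+\|\chi a\|_{L^2_2}+\|\chi^2a\|_{L^2_3},$$
with $\chi$ a cutoff supported in the collars, and one derivative less on the target. The new terms vanish on the support of $\chi$, so Lemma \ref{smooth} is unaffected.

Consider the following map $\Psi_T$. Its variables are framed configurations on the truncated pieces, a point of $\mathcal K$, and all the other variables of the string. Its components are the equations, the endpoint conditions, the normalization of the clock on each cylindrical piece, and the matching of framed boundary values across a neck of length $2T$. The frame is part of the boundary value, so no term of the equation reaches across the neck. Thus $\Psi_T$ depends on $T$ only through the restriction maps of (N), and through tube terms and corrections which tend to zero with all derivatives. Hence $\Psi_T\to\Psi_\infty$ in $C^1$ near $z$.

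Patching across the cuts identifies the kernel and cokernel of $d\Psi_\infty$ with those of the linearized broken string, as in \cite[Theorem 19.1.4]{KM1}. That argument takes place near the cuts, where our equation is the usual one. So $d\Psi_\infty$ is invertible at $z$. By the implicit function theorem, $\Psi_T$ has a unique zero near $z$ for each large $T$, which is nondegenerate and continuous in $T$. Conversely, a solution near $z$ determines $T$, through its clock or through $\ell$. By (E) and the last sentence of (N), it is the zero just found.

Finally, consider the sign. Nondegeneracy says that the clock reading (or the value of $\ell$) which fixes $T$ is a local coordinate on the end. It plays the part of the translation parameter in the derivation of \eqref{signs}, which otherwise uses only linear gluing. The derivatives of the new terms are compact operators on the truncated pieces. Scaling them to zero is a homotopy of Fredholm operators which does not involve the neck, and so commutes with linear gluing. The sign is therefore the one in (O).
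\end{proof}

\part{Equivariant homology for arbitrary three-manifolds}

\section{Floer homology}\label{sec:floer}

The differential of \cite{ME} takes fiber products of chains with whole moduli spaces. Our endpoint maps need not be submersions, and Proposition \ref{ends} concerns only dimensions zero and one. We therefore replace fiber products by intersection numbers, using an equivariant approximation to the diagonal of each orbit.

\subsection{Approximating the diagonal}\label{sec:diag}
The normalized smooth cubical chains on $G$ form a dg-algebra over $\Z$. Choose a quasi-isomorphic subalgebra $\cQ$ spanned by a countable set of cubes closed under faces and products. To find one, start with the identity and with cubes carrying generators of homology. Close up under faces and products, add cubes to bound every cycle which is a boundary in $G$, and repeat countably often. The natural map $\cQ\otimes R\to C_*G$ is a quasi-isomorphism of algebras.

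Let $N$ be one of $\pt,S^2,G$. In the same way choose a countable quasi-isomorphic complex $K(N)$ of cubes in $N$, viewed as correspondences $\pt\to N$, which is a right $\cQ$-module. Choose another, $K^t(N)$, of cubes viewed as correspondences $N\to\pt$, which is a left $\cQ$-module.

Let $\mathcal E(N)$ be Lipyanskiy's geometric chain complex of $N\times N$ \cite{Lip,FMS}, graded by the degree of correspondences. It is generated by smooth maps from compact oriented manifolds with corners, up to diffeomorphism, and smooth cubical chains map to it quasi-isomorphically. A manifold which represents zero is a disjoint union of two parts: one has an orientation-reversing automorphism over $N\times N$, and on the other the map is nowhere an immersion. Multiplication by cubes makes $\mathcal E(N)$ a $\cQ$-bimodule. The diagonal $1\in\mathcal E(N)$ is a cycle, and $a1=1a$ because both sides are the graph of $a$. So $1$ is a cocycle in the sense of Appendix \ref{app:cochains}.

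\begin{lemma}
There are a cocycle $\Pi$ of degree $0$ with values in $K^t(N)\otimes K(N)$, and a cochain $H$ of degree $1$ with values in $\mathcal E(N)$, such that $\delta H=1-\Pi$.
\end{lemma}
\begin{proof}
The product $K^t(N)\otimes K(N)\to\mathcal E(N)$ is a bimodule map, and it is a quasi-isomorphism by the K\"unneth theorem. It therefore induces a quasi-isomorphism on cochains.
\end{proof}

Fix $\Pi$, $H$ and manifolds representing the values $H(\ba)$. Identify each critical orbit with its model $N$. The connectors are generated by the diagonal, these representatives, the cubes of $K$ and $K^t$, and the products of a cube of $K^t$ with a cube of $K$.

\subsection{The instanton complex}
Let $o_\alpha$ be a formal symbol of degree $i(\alpha)$. We regard the marked moduli spaces as cochains, with $\ba$ as the argument, and put
$$D=\sum(-1)^{i(\alpha)}o_\alpha^{-1}M(\alpha,\beta)\,o_\beta,\qquad F=\sum o_\alpha^{-1}M^W(\alpha,\beta)\,o_\beta .$$
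These have degrees $-1$ and $n_W$. Write $\Gamma$ for the corresponding sum over a family, with the parameter placed in front. For an expression $\phi$ going from $Y$ to $Y'$, set $\nabla\phi=\delta\phi-D\phi+(-1)^{|\phi|}\phi D'$. On the algebra of formal composable words in these symbols, define a derivation $\delta$ by
\begin{equation}\label{formal}
\delta D=D^2,\quad\nabla F=0,\quad\nabla\Gamma=F_1-F_0,\quad\delta H=1-\Pi,\quad\delta\Pi=0 .
\end{equation}
Here $F_0$ and $F_1$ belong to the two ends of the family. For a stretching family, $F_1$ means $F^{W_1}F^{W_2}$.

Call a word \emph{allowed} if it begins and ends with one of $D,F,\Gamma$, and no two letters from $\{H,\Pi\}$ are adjacent. Let $K(Y)=\bigoplus_\alpha K(\alpha)o_\alpha$. An allowed word $w$ defines a cochain $\langle w\Pi\rangle$ with values in the linear maps $K(Y)\to K(Y')$, as follows. Expand $x\cdot(w\Pi)(\ba)$ by the product rule for cochains. Each term has the form $(x\,w(\ba')\,y')\,y''$, where $y'\otimes y''$ is a term of $\Pi(\ba'')$. The expression in parentheses is a sum of closed strings. Replace each by its signed count if it has dimension zero, and by zero otherwise.

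\begin{lemma}\label{count}
For allowed words $w$ and $w'$, we have $\delta\langle w\Pi\rangle=\langle(\delta w)\Pi\rangle$ and $\langle w\Pi\rangle\langle w'\Pi\rangle=\langle w\Pi w'\Pi\rangle$.
\end{lemma}
\begin{proof}
The counts respect all relations among chains. Indeed, a degenerate cube, or a connector which is nowhere an immersion, gives a nonzero tangent vector at every point of a string containing it. Such a string is empty if it is regular of dimension zero. An orientation-reversing automorphism of a connector induces one of the string, whose count is then zero.

The second identity is immediate from the definition. For the first, the signed number of boundary points and ends of each one-dimensional closed string is zero. The oriented boundary of $\Delta(\ba)$ is the bar differential \eqref{bar}, and we identified the moduli spaces over these faces in Section \ref{sec:moduli}. So if $Z$ is one of $D,F,\Gamma$, the expression $\partial(Z(\ba))-(-1)^{|Z|}Z(\partial\ba)$ consists of the broken ends and the ends of the family. By Proposition \ref{ends}, these are the first three formulas of \eqref{formal}; the symbols $o_\alpha$ absorb the signs in \eqref{signs}. The last two formulas of \eqref{formal} hold in $\mathcal E(N)$ and $K^t\otimes K$. The Leibniz rule for fiber products now gives the identity.
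\end{proof}

The rest is the algebra of the homological perturbation lemma. Set
$$L=\sum_{n\geq0}(DH)^n,\qquad\widetilde D=LD\Pi,\qquad P=\Pi+H\widetilde D,\qquad S=HL .$$

\begin{lemma}\label{hpl}
We have
$$\delta L=\widetilde DL-LD,\qquad\delta\widetilde D=\widetilde D^2,\qquad\delta P=DP-P\widetilde D,\qquad\nabla S=1-PL .$$
\end{lemma}
\begin{proof}
From \eqref{formal}, $\delta(1-DH)=D(1-DH)-D\Pi$. Since $L$ is the inverse of $1-DH$, we have $\delta L=-L\,\delta(1-DH)\,L$, which is the first identity. Then
$\delta\widetilde D=(\widetilde DL-LD)D\Pi+LD^2\Pi=\widetilde D^2$.
Next, $L=1+DHL$ gives $DP=\widetilde D$, so $\delta P=(1-\Pi)\widetilde D-H\widetilde D^2=DP-P\widetilde D$. Finally,
$$\delta S=(1-\Pi)L-H(\widetilde DL-LD)=1+DS-PL+SD.\qedhere$$
\end{proof}

The sums which arise when we count are finite. Fix $x$ and $\ba$. The degree of the output $y''o_\beta$ is then fixed, and $0\leq\dim y''\leq3+|\ba|$, so only finitely many $\beta$ occur. Each letter $D$ strictly lowers the level, while $F$ and $\Gamma$ raise it by a bounded amount. So only finitely many sequences of intermediate orbits occur. We now omit the brackets $\langle\ \rangle$.

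\begin{definition}
The \emph{framed instanton complex} is the right $C_*G$-module
$$\bC(Y)=B(K(Y),\cQ,C_*G),\qquad dy=\partial y+(-1)^{|y|}y\widetilde D,$$
where $\partial$ is the differential of the bar construction and cochains act as in Appendix \ref{app:cochains}. It is filtered by the levels of the orbits.
\end{definition}

The identity $\delta\widetilde D=\widetilde D^2$ says that $d^2=0$. Since $\widetilde D$ strictly lowers the level, the associated graded complex is a sum of the complexes $B(K(\alpha)o_\alpha,\cQ,C_*G)$. Each has homology $H_*(\alpha;R)[i(\alpha)]$, represented by the elements $x[\,]1$.

\subsection{Cobordism maps}
For regular data on $W$, put $\widetilde F=LFP'$. Lemmas \ref{count} and \ref{hpl} give $\delta\widetilde F=\widetilde D\widetilde F-(-1)^{|F|}\widetilde F\widetilde D'$. So $y\mapsto y\widetilde F$ is a chain map of $C_*G$-modules $\bC(Y)\to\bC(Y')$. By Proposition \ref{compact} it is \emph{bounded}, meaning that it raises the filtration by at most a constant. Homotopies below are also bounded module maps.

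\begin{lemma}\label{compose}
Up to homotopy, $\widetilde F$ is independent of the data on $W$. If $W$ is the composite of $W_1$ and $W_2$, then $\widetilde F^{W_1}\widetilde F^{W_2}\simeq\widetilde F^W$.
\end{lemma}
\begin{proof}
Join two choices of data by a path of metrics and by linear interpolation of all perturbing terms. This preserves \eqref{small}. Correct the path to a regular family $\Gamma$. Then $L\Gamma P'$ is a homotopy between the two maps.

For the composite, choose a regular stretching family. By the last identity of Lemma \ref{hpl}, the word $\pm LF^{W_1}S_1F^{W_2}P'$ is a homotopy between
$$\widetilde F^{W_1}\widetilde F^{W_2}=LF^{W_1}P_1L_1F^{W_2}P'\quad\text{and}\quad LF^{W_1}F^{W_2}P' ,$$
where the subscript refers to $Y_1$. The stretching family makes the latter homotopic to the map defined at $\ell=\ell_0$. (To obtain such a family, first correct the data at $\ell_0$, cut this correction off in $\ell$, and then correct the interior.)

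Now interpolate linearly to data which have no new term on the neck, and a single core term, with source on the incoming end and target both components of the core. Take all tube and core terms of these data to be supported in $1<s<2$. By Proposition \ref{trans} these data and the interpolation may be made regular. The neck can now be regarded as part of the core. The interval $[2,4]$ of the timeline is idle, and deleting it changes no count. What remains are regular data on $W$ without a neck.
\end{proof}

\begin{lemma}\label{cyl}
Let $W=\R\times Y$, with the same choices on both ends. For suitable data, $\widetilde F$ preserves the filtration and is a quasi-isomorphism on the associated graded complex.
\end{lemma}
\begin{proof}
Use the product metric and the constant perturbation $f$, with core $[-1,1]\times Y$, and add a small generic correction. On the core the equation reads $\dot\bA=-\nabla\cL+\sigma$, with $\sigma$ small, so $c'\leq\frac14\|\sigma\|^2$. The total increase of the clock is therefore less than the distance from the critical values to the windows. It follows that no solution has $c(\beta)>c(\alpha)$. A solution with $c(\beta)=c(\alpha)$ never enters a window, and its energy tends to zero with the correction. By the proof of Proposition \ref{compact}, it is close to a constant solution, and $\beta=\alpha$.

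Nondegeneracy implies that the constant solutions of the uncorrected equation are regular and form a copy of $\alpha$. By the implicit function theorem, the unmarked space $M^W(\alpha,\alpha)$ is the graph of a diffeomorphism close to the identity. The smallness required is uniform in $\alpha$, since there are finitely many orbits up to shifts. The level-preserving part of $\widetilde F$ is $F\Pi$. On the elements $x[\,]1$ it uses only the unmarked values of $F$ and $\Pi$, which are homologous to the diagonal, up to sign. So it induces $\pm1$ on each $H_*(\alpha;R)$.
\end{proof}

\subsection{The four functors}

\begin{theorem}\label{functor}
The functors $\mathsf H^\bullet$ of Appendix \ref{app:complete}, applied to $\bC(Y)$, give relatively $\Z/8$-graded functors $\widetilde I,I^+,I^-,I^\infty$ on $\mathsf{Cob}^{U(2)}_{3,b}$. They have the module structures and the exact sequence stated in Theorems \ref{main} and \ref{flavors}.
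\end{theorem}
\begin{proof}
By Lemmas \ref{compose} and \ref{completion}, a cobordism induces a map on $\mathsf H^\bullet(\bC)$ which depends only on the choices at its ends, and these maps compose correctly. Isomorphic cobordisms induce the same map, by transport of the data. This includes changing $\gamma$ by a homotopy, since homotopic arcs in a 4-manifold are ambient isotopic. With the same choices on both ends, the map of the cylinder is idempotent. It is invertible by Lemmas \ref{cyl} and \ref{completion}, so it is the identity. Cylinders with different choices therefore give a transitive system of isomorphisms, and we obtain relatively $\Z$-graded functors.

Let $\tau_Y$ be the cylinder whose bundle identification at one end is changed by a gauge transformation of degree one. It is an automorphism of $(Y,E,b)$, and it shifts the grading by $\pm8$. We may support the gauge transformation in a small ball near $b$, and then it extends along the path in any cobordism. So $\tau$ commutes with all morphisms. Taking coinvariants of $\tau$ gives the $\Z/8$-graded functors. The module structures and the exact sequence come from Lemma \ref{completion}.
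\end{proof}

Only finitely many orbits contribute to the homology of the associated graded complex in any three consecutive degrees. So in each degree the homology of the truncations stabilizes, and $\widetilde I$ is finitely generated. For the product bundle, normalize $i(\alpha)$ to be the grading from $\alpha$ to the product connection, computed with the perturbation turned off and a small positive weight at that end. The unperturbed extended Hessian there has kernel of dimension $3+3b_1(Y)$ for every metric. Hence the cylinder maps preserve this normalization, and the grading is absolute.

\section{Comparisons and examples}\label{sec:compare}

\subsection{Comparison with Miller Eismeier's theory}
The following result completes the proofs of Theorems \ref{main} and \ref{flavors}.

\begin{theorem}
On $\mathsf{Cob}^{U(2),w}_{3,b}$, the functors of Theorem \ref{functor} are naturally isomorphic to those of \cite{ME}, compatibly with the module structures and exact sequences.
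\end{theorem}
\begin{proof}
Let $(Y,E)$ be weakly admissible, and let $f$ be regular in the sense of \cite{ME}. Write $D_{\mathrm{eq}}$ and $F_{\mathrm{eq}}$ for our moduli spaces with all new terms equal to zero, using on a cobordism a perturbation which is regular in that same sense. The unrolled complex of \cite[\S6.3]{ME} is $CI=\bigoplus_\alpha C^{\mathrm{gm}}_*(\alpha;R)o_\alpha$. In our sign conventions its differential is $\partial x+(-1)^{|x|}xD_{\mathrm{eq}}$, and its cobordism maps are $x\mapsto xF_{\mathrm{eq}}$. Here the moduli spaces are unmarked and compactified, and only those of degree at most $4$ are used. Marks on these spaces are always idle, so they contribute nothing to our counts. By equivariance, both endpoint maps are submersions, also on the ideal spaces. Since $i-8c$ is bounded, the level and index filtrations of $CI$ have the same completions. So the invariants of \cite{ME} are $\mathsf H^\bullet(CI)$, modulo periodicity.

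Now let $W$ be any cobordism from $(Y,f)$, with $h=0$, to a manifold $Y'$ with a regular radial perturbation. By Proposition \ref{trans}, we can make regular all strings which start on $W$ and end at a point. They remain regular when preceded by any product of cubes and regular equivariant moduli spaces. Regard these strings as manifolds over their initial orbits, cover their strata by closed discs, and let $\mathcal F$ be the resulting countable collection. We enlarge $\mathcal F$ in the same way whenever further data or families are used. The chains transverse to $\mathcal F$ form a subcomplex $CI^{\mathcal F}$ which is closed under $\cQ$. By \cite[Lemma 6.12]{ME}, its inclusion in $CI$ is a quasi-isomorphism on each orbit. Hence so is the multiplication map
$$B(CI^{\mathcal F},\cQ,C_*G)\to CI .$$

We claim that the counts of Lemma \ref{count} make sense, and that the lemma holds, when the input $x$ is a geometric chain in $CI^{\mathcal F}$. There are three points to check.
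\begin{itemize}
\item Consider a limit of closed strings of dimension at most one. The part following the equivariant factors is a nonempty manifold, so it has degree at least $-3$. The equivariant factors have nonnegative degrees, so each has degree at most $4$. These are regular, and they are the ones used in $CI$.
\item A chain with small image is nowhere an immersion, and an achiral chain has an orientation-reversing automorphism. Both give zero counts, so the relations of $C_*^{\mathrm{gm}}$ are respected.
\item Broken ends occur over the top stratum of $x$, which is smooth. Near a point over a codimension one face of $x$, the string is a one-dimensional $\delta$-chain. By the proof of \cite[Lemma 6.7]{ME}, the signed number of its branches there is the boundary sign of that point.
\end{itemize}
By Lemma \ref{hpl}, the word $\Phi_W=FP'$ therefore defines a bounded chain map
$$\Phi_W:B(CI^{\mathcal F},\cQ,C_*G)\to\bC(Y').$$
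The homotopies $\Gamma P'$ show that it is independent of the data on $W$.

Take $W$ to be the cylinder from $(Y,f,0)$ to $(Y,f,h)$, and write $\Phi_Y=F^YP$. The proof of Lemma \ref{cyl} did not use that the two radial perturbations were equal. So $\Phi_Y$ is a quasi-isomorphism on associated graded complexes. Together with the multiplication map, it gives an isomorphism $\mathsf H^\bullet(CI)\cong\mathsf H^\bullet(\bC(Y))$.

Finally, let $W:Y\to Y'$ be a morphism of $\mathsf{Cob}^{U(2),w}_{3,b}$. The homotopies in the proof of Lemma \ref{compose} give
$$\Phi_Y\widetilde F^W=F^YPLF^WP'\simeq F^YF^WP'\simeq\Phi_W,\qquad F^W_{\mathrm{eq}}\Phi_{Y'}=F^W_{\mathrm{eq}}F^{Y'}P'\simeq\Phi_W .$$
In the second stretching family the correction decays as $\ell\to\infty$, so the limiting equation on $W$ is the equivariant one. This proves naturality. Applied to cylinders and to $\tau_Y$, it shows that the isomorphisms respect the transitive systems and the periodicity.
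\end{proof}

\subsection{Two examples}

\begin{example}
On $S^1\times S^2$ with the product bundle, the framed flat connections form a Morse--Bott critical manifold $SU(2)$. Let $f$ be a small multiple of the cylinder function given by the trace of the holonomy around $S^1$. It restricts to a height function on $SU(2)$. So up to shifts there are two critical orbits, both points, with indices differing by $3$. No two generators lie in adjacent degrees, and therefore $\widetilde I(S^1\times S^2;R)\cong H_*(S^3;R)$ as relatively graded groups.
\end{example}

\begin{example}\label{ex:S2S2}
Let $W:S^3\to S^3$ be $S^2\times S^2$ with two balls removed, with the product bundle. The trivial connection on $W$ has cokernel $H^+(W)\otimes\fg=\fg$, so no invariant perturbation is regular. We show that $W$ acts on $I^-(S^3;\Z)=H^{-*}(BG;\Z)$ by multiplication by the Euler class of $\fg$, the nonzero element of $H^3(BG;\Z)=\Z/2$.

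Take $f=0$. All orbits are points, with indices in $8\Z$, so we may take $\Pi=1$ and $H=0$. Then $\widetilde D=0$ for dimension reasons, and $\bC(S^3)$ is a sum of bar resolutions of $\Z$. On $W$, the moduli space of instanton number $n$ has degree $8n-3+|\ba|$. For small perturbing terms it is empty if $n<0$, and if $n=0$ it lies near the trivial connection. So $\widetilde F$ is a cocycle of degree three on the bar construction of $\cQ$, and it acts by the Yoneda product.

The linearized framed equation at the trivial connection has no kernel. Solving the equation modulo its cokernel therefore assigns to each step function $g$ an obstruction $\sigma(g)\in\fg$. By \eqref{theta}, we have $\sigma(g_0g)=g_0\sigma(g)$ for constant $g_0$. The step functions form a model for $EG$, and the maps $\Delta(\ba)\to EG/G$ give the usual identification of the bar construction with chains on $BG$. Thus $\sigma$ is a section of $EG\times_G\fg$. The cocycle $\widetilde F$ counts its zeros, and so represents the Euler class.
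\end{example}

\appendix
\section{Cochains and completions of dg-modules}

\subsection{Cochains}\label{app:cochains}
Let $\mathbb B=\bigoplus_{m\geq0}\cQ\otimes\cQ[1]^{\otimes m}\otimes\cQ$ be the unreduced bar resolution of the bimodule $\cQ$. With $\varepsilon_j=\sum_{n\leq j}(|a_n|+1)$, its differential is
\begin{equation}\label{bar}
\begin{split}
\partial[a_1|\cdots|a_m]={}&-a_1[a_2|\cdots|a_m]-\sum_{j}(-1)^{\varepsilon_{j-1}}[\cdots|\partial a_j|\cdots]\\
&-\sum_{j<m}(-1)^{\varepsilon_j}[\cdots|a_ja_{j+1}|\cdots]+(-1)^{\varepsilon_{m-1}}[a_1|\cdots|a_{m-1}]a_m .
\end{split}
\end{equation}
A \emph{cochain} with values in a bimodule $\mathcal E$ is a Hochschild cochain, that is, a graded bimodule map $\phi:\mathbb B\to\mathcal E$. Its differential is $\delta\phi=\partial\phi-(-1)^{|\phi|}\phi\partial$. Since $\mathbb B$ is a free bimodule on generators of nonnegative degree, a quasi-isomorphism of bimodules induces one on cochains. A central cycle of $\mathcal E$ defines a cocycle supported on the empty sequence $[\,]$.

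When values can be multiplied, cochains are multiplied by
$$(\phi\psi)(\ba)=\sum_{\ba=[\ba'|\ba'']}(-1)^{|\psi||\ba'|}\phi(\ba')\psi(\ba''),$$
and $\delta$ is a derivation. For a right module $K$, put $B(K,\cQ,C_*G)=K\otimes_\cQ\mathbb B\otimes_\cQ C_*G$, with scalars extended to $R$. A cochain with values in the linear maps $K\to K'$, written on the right, acts by
$$(x\,\ba\,q)\phi=\sum_{\ba=[\ba'|\ba'']}(-1)^{|\phi|(|\ba|+|q|)}\big(x\phi(\ba')\big)\,\ba''\,q .$$
This action is $C_*G$-linear in the graded sense and respects products. It satisfies $\partial(y\phi)=(\partial y)\phi+(-1)^{|y|}y\,\delta\phi$.

\subsection{Completions}\label{app:complete}
Let $C^+,C^-,C^\infty$ be the bar, cobar and Tate complexes for right $C_*G$-modules, as in the appendix of \cite{ME}, and let $\widetilde C$ be the identity functor. These are dg-functors which preserve quasi-isomorphisms. Let $M$ be a dg-module with an increasing filtration by submodules $M_{\leq c}$. Assume that it jumps at a discrete set of real numbers, and that it splits as a filtration of graded modules. Following \cite[\S A.8]{ME} and Helle \cite{He}, put
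$$\mathsf H^\bullet(M)=H\Big(\lim_{c'\to-\infty}\ \operatorname*{colim}_{c\to\infty}\ C^\bullet(M_{\leq c}/M_{\leq c'})\Big).$$

\begin{lemma}\label{completion}
Bounded module maps induce maps on $\mathsf H^\bullet$, which depend only on their bounded homotopy class. A filtered map which is a quasi-isomorphism on the associated graded complex induces an isomorphism. The group $\widetilde{\mathsf H}(M)$ is naturally an $H_*(G;R)$-module. The other three are naturally $H^{-*}(BG;R)$-modules, and form a natural exact sequence as in Theorem \ref{flavors}.
\end{lemma}
\begin{proof}
Bounded maps and homotopies act on the system of subquotients after a shift of indices, which does not change the limit. A quasi-isomorphism on the associated graded complex is one on every subquotient, by the five lemma. This is preserved by $C^\bullet$ and by the colimit. It is preserved by the inverse limit because the splitting makes the transition maps surjective. The module structures and the exact sequence are those of \cite[\S\S6.4 and A.8]{ME}. They come from natural transformations applied to the subquotients, and so do not use the periodicity assumed there.
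\end{proof}

\end{document}
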